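# Cubic quasilinear Schrödinger flows: global well-posedness from the mass identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of the theorems of Ifrim, Pineau and Tataru on small data well-posedness and scattering for cubic quasilinear Schrödinger equations with a nondegenerate metric. One argument covers all signatures and all dimensions $n\ge2$, and every space-time estimate is derived from the local conservation of mass. The result is also stronger: in two dimensions we obtain global well-posedness and scattering for all $s>3/2$ without assuming that the equation is conservative.

## 1. Introduction

We consider, on $\mathbb R\times\mathbb R^n$, the equations

$$iu_t+\partial_j\big(g^{jk}(u)\partial_ku\big)=N(u,\nabla u),\tag{Q}$$

$$iu_t+g^{jk}(u,\nabla u)\partial_j\partial_ku=N(u,\nabla u),\tag{DQ}$$

with $u(0)=u_0$. The functions $g$ and $N$ are smooth in the real sense. The matrix $g=g_0+h$ is real and symmetric, and $g_0=g(0)$ is invertible, of any signature. The equations are *cubic*: at the origin, $h$ vanishes to second order and $N$ to third order. In (Q), $N$ is a polynomial of degree at most two in $(\nabla u,\nabla\bar u)$. We allow $u$ to have several complex components. Write $\Delta_0=g_0^{jk}\partial_j\partial_k$.

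### Known results

We give the exponents for (Q); those for (DQ) are larger by one.

Local well-posedness for smooth, localized data is due to Kenig, Ponce, Rolvung and Vega [KPV, KPRV]. In $H^s$ with $s>\frac{n+3}2$, it was proved for small data by Marzuola, Metcalfe and Tataru [MMT] (see also [SZ]). Pineau and Taylor [PT] treated large nontrapping data in any signature.

The best results are due to Ifrim and Tataru [IT] for definite $g_0$, and to Ifrim, Pineau and Tataru [IPT, Theorems 4, 6, 7, 8] in general. For small data they prove local well-posedness when $s>\frac{n+1}2$. They prove global well-posedness and scattering in three cases:

- $n\ge3$ and $s>\frac{n+1}2$;
- $n=2$ and $s\ge2$;
- $n=2$, $s>\frac32$, and the equation is *conservative*, meaning that the symbol of its phase-invariant cubic part is real on the diagonal.

(For definite metrics, the second case is quoted in [IPT2] with $s\ge\frac74$.) I know of no other proof of these theorems.

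### The result

**Theorem.** *Let $n\ge2$. Let $s>\frac{n+1}2$ for (Q), or $s>\frac{n+3}2$ for (DQ), and fix any $\sigma_*\ge s$. There are $\epsilon_0>0$ and a map $u_0\mapsto u$ from $\mathcal B=\{\|u_0\|_{H^s}\le\epsilon_0\}$ to $C_b(\mathbb R;H^s)$ with the following properties.*

*(a) The function $u$ solves the equation with data $u_0$. If $u_0\in H^\sigma$ with $s\le\sigma\le\sigma_*$, then $u\in C_b(\mathbb R;H^\sigma)$ and $\|u\|_{L^\infty H^\sigma}\lesssim\|u_0\|_{H^\sigma}$.*

*(b) The map is continuous, and $\|u-u'\|_{L^\infty L^2}\lesssim\|u_0-u_0'\|_{L^2}$.*

*(c) Every solution in $C([0,T];H^{s+1})$ with data in $\mathcal B$ coincides with $u$. Data in $\mathcal B\cap H^\infty$ give such regular solutions, so in general $u$ is the unique limit of regular solutions.*

*(d) The limits $u_\pm=\lim_{t\to\pm\infty}e^{-it\Delta_0}u(t)$ exist in $H^s$ and depend continuously on $u_0$ in $H^s$.*

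This contains all four theorems of [IPT]. As there (see [IPT, Remark 3.1 and §9.2]), the range of higher regularities is fixed before the smallness constant.

### What is new

The statement is new in that it removes the conservative hypothesis.

The proof rests on a new $L^4_{t,x}$ inequality, Lemma 2. It is obtained by applying the transversal bilinear estimate at every scale of a Whitney decomposition. It bounds $\|w\|_{L^4}^4$ *linearly* in an $L^1$ pairing with $(i\partial_t+\Delta_0)w$. At frequency $\lambda$, the variable part of the metric costs a factor $\lambda\log(2\lambda)$ in this pairing. The $L^4$ norm therefore loses only a quarter of a derivative and a logarithm. In [IPT] the loss in two dimensions is half a derivative, and §8 there notes that a quarter is what would be needed to drop the conservative hypothesis.

With this estimate every cubic interaction is perturbative, and one trilinear lemma suffices. We do not need the following parts of the earlier proofs:

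- momentum identities and the Morawetz functionals for balanced interactions;
- the spaces $U^p$ and $V^p$, and the Strichartz estimates;
- the classification of resonances and the normal form corrections;
- the earlier local theory and the nontrapping analysis;
- separate arguments for different dimensions.

We neither use nor reprove the auxiliary balanced bilinear and Strichartz bounds of [IPT]. Apart from standard facts on Sobolev spaces, our only external input is the Littlewood–Paley inequality.

Several ideas are borrowed. Lemma 1 is a version of the mass–mass interaction estimate of [IPT, §7.2], in the tradition of [PV]; compare the div–curl method in [TZ]. Translation-averaged bilinear bounds also appear, for water waves, in [IPT2]. Measuring a source by its $L^1$ product with the solution follows [IT]. Whitney decompositions were used to pass from bilinear to linear estimates in [TVV]. We also use Meyer's telescoping formula [M], Tao's frequency envelopes [T], and artificial viscosity as in [KPV].

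## 2. Notation

Until the last step we consider (Q), so $s>\frac{n+1}2$. Fix $\kappa$, $\gamma$ and an even integer $M$ with

$$s=1+2\kappa+\gamma,\qquad \kappa>\tfrac{n-1}4,\qquad 0<\gamma<\tfrac12,\qquad M>\sigma_*+3 .$$

We work on $[0,T]\times\mathbb R^n$ with $T<\infty$. We write $\|\cdot\|_p$ for the space-time $L^p$ norm and $\|\cdot\|$ for the $L^2_x$ norm. Implicit constants do not depend on $T$, on the frequencies, or on the viscosity $\eta$ introduced below. Put

$$L_G=i\partial_t+\partial_jG^{jk}\partial_k,\qquad L_0=i\partial_t+\Delta_0,\qquad \Lambda=(1-\Delta)^2 .$$

Translations $\tau_z$ are spatial. An *average* of a family of functions is its integral against a complex measure of total variation $O(1)$. We write $\mathcal A|f|$ for an average of translates of $|f|$ against a positive measure.

Let $K_r(x)=c_nr^n\langle rx\rangle^{-n-1}$, normalized to have integral one. Then $K_r*K_r\lesssim K_r$. A multiplier whose symbol is a smooth bump adapted to a ball of radius $r$ has kernel $O(K_r)$. Hence, if $\hat w$ is supported in $B(\xi,r)$,

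$$|w|+r^{-1}|(\nabla-i\xi)w|\lesssim K_r*|w|\le (K_r*|w|^2)^{1/2}.\tag{1}$$

We use the Littlewood–Paley inequality [S, Ch. IV] in the following form. Suppose the multipliers $T_\nu$, $\nu\in2^{\mathbb Z}$, have symbols supported where $|\xi-\xi_0|\approx\nu$, with derivatives of each order $j$ bounded by $C_j\nu^{-j}$. Then

$$\Big\|\Big(\sum_\nu|T_\nu f|^2\Big)^{1/2}\Big\|_{L^p_x}\lesssim\|f\|_{L^p_x},\qquad1<p<\infty.\tag{2}$$

By modulation, the constant is independent of $\xi_0$.

## 3. Two consequences of the mass identity

A *wave in $B(\xi,r)$* is a function $w\in C^1([0,T];L^2)$ with spatial Fourier support in $B(\xi,r)$, together with a metric $G$. Here $G(t,x)$ is a real symmetric matrix with bounded spatial gradient and

$$|G-g_0|\le \frac r{r+|\xi|}.$$

Translating both $w$ and $G$ gives another wave.

**Lemma 1.** *There is $R=R(n,g_0)\ge2$ with the following property. Let $w,w'$ be waves in $B(\xi,r)$ and $B(\xi',r')$, with $|\xi-\xi'|\ge R(r+r')$. Set*

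$$\mathcal E=\sum_{t\in\{0,T\}}\|w(t)\|^2\|w'(t)\|^2+\int_0^T\Big(\|w'\|^2\|wL_Gw\|_{L^1_x}+\|w\|^2\|w'L_{G'}w'\|_{L^1_x}\Big)dt .$$

*Then, for every $\rho>0$,*

$$\|(K_\rho*|w|)\,w'\|_2^2\lesssim\frac{\rho^{n-1}}{|\xi-\xi'|}\,\mathcal E,\qquad \|ww'\|_2^2\lesssim\frac{\min(r,r')^{n-1}}{|\xi-\xi'|}\,\mathcal E.\tag{3}$$

*Proof.* Put $m=|w|^2$ and $J=2G\operatorname{Im}(\bar w\nabla w)$. Then

$$\partial_tm+\operatorname{div}J=2\operatorname{Im}(\bar wL_Gw),\qquad |J-2g_0\xi\,m|\le C_0\,r\,K_r*m.\tag{4}$$

The inequality follows from (1), the bound on $G-g_0$, and the formula $J=2G\xi\,m+2G\operatorname{Im}(\bar w(\nabla-i\xi)w)$. Define $m'$ and $J'$ in the same way.

Write $2g_0(\xi-\xi')=Ve$ with $V>0$ and $|e|=1$. Since $g_0$ is invertible, $V\approx|\xi-\xi'|$. For $b\in\mathbb R$ put $X=\rho\,e\cdot(x-y)-b$ and

$$H(b)=\int_0^T\!\!\iint\frac{m(t,x)\,m'(t,y)}{1+X^2}\,dx\,dy\,dt,\qquad H^*=\sup_bH(b)<\infty .$$

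Differentiate $\iint\arctan(X)\,m(t,x)m'(t,y)\,dx\,dy$ in time, and integrate over $[0,T]$. The identity in (4) gives

$$\rho\int_0^T\!\!\iint\frac{e\cdot\big(J(x)m'(y)-m(x)J'(y)\big)}{1+X^2}\,dx\,dy\,dt\le\pi\mathcal E .$$

Translating $m$ or $m'$ in $H(b)$ only changes $b$. So the inequality in (4) yields

$$\rho VH(b)\le\pi\mathcal E+\rho\,C_0(r+r')H^*.$$

For $R$ large we have $C_0(r+r')\le V/2$, and hence $H^*\lesssim\mathcal E/(\rho V)$.

The first bound in (3) follows, because $(K_\rho*|w|)^2\le K_\rho*m$ and $K_\rho(z)\lesssim\rho^n(1+(\rho\,e\cdot z)^2)^{-1}$. For the second, assume by symmetry that $r\le r'$, take $\rho=r$, and use (1). ∎

**Lemma 2.** *Let $w\in C^1([0,T];L^2)$ have Fourier support in $B(0,3\lambda)$. Put $f=L_0w$ and $E=\|w\|_{L^\infty L^2}$. There is a function $\tilde w$ such that*

$$\|w\|_4^4\lesssim\lambda^{n-2}E^2\big(E^2+\|\tilde wf\|_1\big),\tag{5}$$

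$$|\tilde w|\lesssim\sum_{\nu\in2^{\mathbb Z},\ \nu\le\lambda}K_\nu*|w|,\qquad \|\tilde w(t)\|_{L^p_x}\lesssim\|w(t)\|_{L^p_x}\quad(p=2,4).\tag{6}$$

*Proof.* We may assume $E>0$. Choose a smooth $\chi\ge0$, supported in the unit ball, whose translates by $k\in n^{-1}\mathbb Z^n$ sum to one. For $\nu\in2^{\mathbb Z}$, let $\Pi_{\nu k}$ be the multiplier with symbol $\chi(\xi/\nu-k)$. Put $w_{\nu k}=\Pi_{\nu k}w$ and $f_{\nu k}=\Pi_{\nu k}f$. Write $k\sim l$ if $2R\le|k-l|\le17R$.

*Step 1: Whitney decomposition.* We claim that

$$\|w\|_4^4\lesssim\sum_{\nu\le\lambda}\sum_{k\sim l}\sup_z\|w_{\nu k}\,\tau_zw_{\nu l}\|_2^2.\tag{7}$$

Up to a constant, $\int|w|^4dx$ is the absolutely convergent integral of $\hat w(\xi_1)\overline{\hat w(\xi_2)}\hat w(\xi_3)\overline{\hat w(\xi_4)}$ over $\xi_1-\xi_2+\xi_3-\xi_4=0$. On this set put

$$\zeta=\xi_1-\xi_2=\xi_4-\xi_3,\qquad\zeta'=\xi_1-\xi_4=\xi_2-\xi_3 .$$

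Insert a dyadic partition of unity $\sum_\nu\psi(\zeta/\nu,\zeta'/\nu)$ on $\mathbb R^{2n}\setminus\{0\}$, where $\psi$ is smooth and supported in $4R\le\max(|\zeta|,|\zeta'|)\le16R$. Only $\nu\le\lambda$ contribute.

In the $\nu$-th term, expand each of the four factors as $w=\sum_kw_{\nu k}$. A quadruple $(k_1,\dots,k_4)$ contributes only if its diameter is $O(1)$ and

$$k_1\sim k_2\ \text{ and }\ k_3\sim k_4,\qquad\text{or}\qquad k_1\sim k_4\ \text{ and }\ k_2\sim k_3 .$$

Since $\hat\psi\in L^1$, its contribution is an average of the integrals of $w_{\nu k_1}\bar w_{\nu k_2}w_{\nu k_3}\bar w_{\nu k_4}$ with the factors translated. Apply Cauchy–Schwarz in $(t,x)$ to the two related pairs. Each pair occurs in $O(1)$ quadruples, so (7) follows.

*Step 2: applying Lemma 1.* For $k\sim l$, Lemma 1 applies to $w_{\nu k}$ and $\tau_zw_{\nu l}$, with $G=G'=g_0$ and $r=r'=\nu$. The resulting factor is $\nu^{n-2}\le\lambda^{n-2}$. Define

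$$\omega_{\nu k}(t)=\sum_{l:\,l\sim k}\|w_{\nu l}(t)\|^2,\qquad \Omega_t(\phi)=\sum_{\nu\le\lambda}\sum_k\omega_{\nu k}(t)\int|w_{\nu k}(t)|\,|\Pi_{\nu k}\phi|\,dx .$$

Then (7) gives

$$\|w\|_4^4\lesssim\lambda^{n-2}\Big(\Omega_0(w(0))+\Omega_T(w(T))+\int_0^T\Omega_t(f(t))\,dt\Big).\tag{8}$$

*Step 3: summing over scales.* By Plancherel's theorem,

$$\omega_{\nu k}(t)=\int c_{\nu k}(\xi_0)\,|\hat w(t,\xi_0)|^2\,d\xi_0,\qquad c_{\nu k}(\xi_0)=\sum_{l:\,l\sim k}\chi(\xi_0/\nu-l)^2\le1 .$$

Fix $\xi_0$. If $c_{\nu k}(\xi_0)\ne0$, then $2R-1\le|k-\xi_0/\nu|\le17R+1$. This leaves $O(1)$ values of $k$ for each $\nu$. For each of them, the symbol of $\Pi_{\nu k}$ is supported where $|\xi-\xi_0|\approx\nu$. By Cauchy–Schwarz, Hölder and (2),

$$\sum_{\nu,k}c_{\nu k}(\xi_0)\int|w_{\nu k}|\,|\Pi_{\nu k}\phi|\,dx\lesssim\|w(t)\|_{L^p_x}\|\phi\|_{L^{p'}_x}.$$

Integrating against $|\hat w(t,\xi_0)|^2d\xi_0$, we obtain

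$$\Omega_t(\phi)\lesssim E^2\|w(t)\|_{L^p_x}\|\phi\|_{L^{p'}_x}\qquad(p=2,4).\tag{9}$$

In particular, the two boundary terms in (8) are $O(E^4)$.

With $\operatorname{sgn}z=z/|z|$ and $\operatorname{sgn}0=0$, define

$$\tilde w=E^{-2}\sum_{\nu\le\lambda}\sum_k\omega_{\nu k}\,\Pi_{\nu k}\big(|w_{\nu k}|\operatorname{sgn}f_{\nu k}\big).$$

The kernel of $\Pi_{\nu k}$ is $O(K_\nu)$, and $\sum_k\omega_{\nu k}\lesssim E^2$. This gives the pointwise bound in (6). It also gives uniform convergence of the series, because $K_\nu*|w|\lesssim\nu^{n/2}E$.

The pairing of any partial sum with $\phi$ is at most $E^{-2}\Omega_t(\phi)$ in absolute value. By (9), the partial sums are $O(\|w(t)\|_{L^p_x})$ in $L^p_x$. Hence they converge weakly in $L^p_x$, and the rest of (6) holds. Finally, $\Omega_t(f(t))=E^2\int\tilde w\bar f\,dx$, so (8) implies (5). ∎

## 4. The linear estimate

From now on, $\lambda,\mu,\alpha\in\{1,2,4,\dots\}$. Let $P_{\le\rho}$ have symbol $\varphi(\xi/\rho)$, where $0\le\varphi\le1$ is smooth and radial, equals one on $B(0,1)$, and is supported in $B(0,2)$. Put $P_1=P_{\le1}$, and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for $\lambda\ge2$.

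Let $\delta=1/(100R)$. Split each $P_\lambda$ into $O(1)$ multipliers $P_Q$ whose symbols are bumps adapted to balls $Q=B(\xi_Q,\delta\lambda)$, with $\xi_Q$ in the support of the symbol of $P_\lambda$. We call $Q$ a *block* of frequency $\lambda_Q=\lambda$. Let $\tilde P_Q$ have a bump symbol equal to one on $B(\xi_Q,2\delta\lambda)$ and supported in $B(\xi_Q,3\delta\lambda)$. We write $v_\lambda=P_\lambda v$ and $v_Q=P_Qv$.

Two blocks are *transversal* if

$$|\xi_Q-\xi_{Q'}|\ge(\lambda_Q+\lambda_{Q'})/100 .$$

This is the hypothesis of Lemma 1. It holds whenever $\lambda_Q\ge8\lambda_{Q'}$.

For a wave $w$ in $Q$, set

$$[w]=\|w\|_{L^\infty L^2}+\|wL_Gw\|_1^{1/2}+\lambda_Q^{-\kappa}\|w\|_4<\infty .$$

For any measurable function $\phi$, let $\|\phi\|_{S_Q}$ be the least $C$ such that

$$\|\phi\|_4\le C\lambda_Q^\kappa,\qquad \|\phi w'\|_2\le C\,\frac{\min(\lambda_Q,\lambda_{Q'})^{2\kappa}}{\max(\lambda_Q,\lambda_{Q'})^{1/2}}\,[w']\tag{10}$$

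for all waves $w'$ in blocks $Q'$ transversal to $Q$. By Lemma 1,

$$\|w\|_{S_Q}\lesssim[w]\quad\text{for every wave $w$ in $Q$}.\tag{11}$$

We measure sources by

$$\|f\|_{Y_Q}=\sup\{\|\phi f\|_1:\ \|\phi\|_{S_Q}\le1\}.$$

The norms $S_Q$ and $Y_Q$ are translation invariant, are monotone in the absolute value, and satisfy Minkowski's integral inequality. So averaging over translates is bounded on both. In particular,

$$\|P_Qf\|_{Y_Q}+\lambda_Q^{-1}\|P_Q\nabla f\|_{Y_Q}\lesssim\|\tilde P_Qf\|_{Y_Q}\lesssim\|f\|_{Y_Q}.$$

**Proposition 3.** *Let $w$ be a wave in a block $Q$ of frequency $\lambda$, and let $\eta\ge0$. Suppose that $(L_G+i\eta\Lambda)w=f$ and $\|(L_G-L_0)w\|_{Y_Q}\lesssim\lambda[w]$. Then*

$$[w]\lesssim\|w(0)\|+\|f\|_{Y_Q}.$$

*Proof.* Call the right side $b$. We may assume $b<[w]$. By (11), $\|wf\|_1\lesssim b[w]$. The mass identity gives

$$\tfrac d{dt}\|w\|^2+2\eta\langle\Lambda w,w\rangle=2\operatorname{Im}\int\bar wf\,dx .$$

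The symbol of $\Lambda$ is comparable to $\lambda^4$ on $Q$, so $\|w\|\,\|\Lambda w\|\lesssim\langle\Lambda w,w\rangle$. Therefore

$$\|w\|_{L^\infty L^2}^2+\eta\int_0^T\|w\|\,\|\Lambda w\|\,dt+\|wL_Gw\|_1\lesssim b[w].\tag{12}$$

Let $\tilde w$ be given by Lemma 2. We claim that

$$\|\tilde w\|_{S_Q}\lesssim\log(2\lambda)\,[w].$$

The $L^4$ condition in (10) follows from (6). For the bilinear condition, use the pointwise bound in (6). The $O(\log 2\lambda)$ terms with $1\le\nu\le\lambda$ are averages of translates of $|w|$, so (11) applies to each. For $\nu<1$, the first bound in (3) gives

$$\|(K_\nu*|w|)\,w'\|_2\lesssim\nu^{(n-1)/2}\max(\lambda,\lambda_{Q'})^{-1/2}[w][w'] .$$

This is summable over $\nu<1$ because $n\ge2$, and the claim follows.

Now write $L_0w=f-(L_G-L_0)w-i\eta\Lambda w$. Use the claim for the first two terms. For the third, use (12) and the $L^2_x$ bound in (6). This gives

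$$\|\tilde wL_0w\|_1\lesssim\lambda\log(2\lambda)[w]^2 .$$

By (5) and (12),

$$\|w\|_4^4\lesssim\lambda^{n-1}\log(2\lambda)\,b[w]^3\lesssim\lambda^{4\kappa}\,b[w]^3 .$$

Together with (12), this shows $[w]^4\lesssim b[w]^3$. ∎

## 5. Estimates for products

For $0\le\eta\le1$, consider

$$(L_{g(u)}+i\eta\Lambda)u=N(u,\nabla u).\tag{13}$$

A solution is *regular* if it lies in $C([0,T];H^{s+1})$ when $\eta=0$, or in $C([0,T];H^{s+2})$ when $\eta>0$. For a regular solution $u$ and a block $Q$ of frequency $\lambda$, we give each component of $u_Q$ the metric

$$G_\lambda=g_0+h_\lambda,\qquad h_\lambda:=P_{\le\delta\lambda/2}\,h(u).$$

Put $d_\lambda=\sum_{\lambda_Q=\lambda}[u_Q]$, summing also over components. In this section and the next we make the bootstrap assumption

$$d_\lambda\le\epsilon\lambda^{-s}\quad\text{for all }\lambda,\tag{14}$$

where $\epsilon$ is a small constant. Bernstein's inequality then gives $\|u\|_\infty\lesssim\epsilon$. Hence $|h_\lambda|\le\delta/3$, and the components of $u_Q$ are indeed waves.

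Let $U$ denote either $u$ or a pair $(u,u')$ of regular solutions, each satisfying (14). The letter $a$ denotes any function $F(U)$, where $F$ is smooth, $F(0)=0$, and $F$ belongs to a finite list determined by the equation. We write $Dv$ for $v$ or any of its first spatial derivatives.

Products are written schematically: each factor may be replaced by a component, conjugated, and translated independently of the others. All estimates are uniform in these choices. By Taylor's formula, $N(u,\nabla u)$ is a finite sum of terms $a\,Du\,Du$. We often use that $Dv_Q$ is $\lambda_Q$ times an average of translates of $v_Q$.

Finally, put $a^\lambda=a-P_{\le\lambda/16}\,a$ for $\lambda\ge16$, and $a^\lambda=a$ for $\lambda\le8$.

**Lemma 4.** *For every block $Q$ of frequency $\lambda$ and every $\phi$,*

$$\|U\phi\|_2+\|a\phi\|_2\lesssim\epsilon\lambda^{-1/2}\|\phi\|_{S_Q},\qquad\|DU\,\phi\|_2\lesssim\epsilon\lambda^{-\gamma}\|\phi\|_{S_Q}.\tag{15}$$

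*Moreover,*

$$|a^\lambda|\lesssim\sum_\mu\min(1,\mu/\lambda)^M\mathcal A|U_\mu|,\qquad\|a^\lambda\|_4\lesssim\epsilon\lambda^{-1-\kappa}.\tag{16}$$

*Proof.* Normalize $\|\phi\|_{S_Q}=1$. If $Q'$ is transversal to $Q$, then (10) and (14) give

$$\|U_{Q'}\phi\|_2\lesssim\epsilon\lambda_{Q'}^{-1-\gamma}\lambda^{-1/2}.$$

There are $O(1)$ other blocks $Q'$, all of frequency comparable to $\lambda$. For these,

$$\|U_{Q'}\phi\|_2\le\|U_{Q'}\|_4\|\phi\|_4\lesssim\epsilon\lambda^{-1-\gamma}.$$

Sum over $Q'$, with an extra factor $\lambda_{Q'}$ in the case of $DU$. Since $|F(U)|\lesssim|U|$, this proves (15).

For (16), put $U_{<\mu}=\sum_{\alpha<\mu}U_\alpha$ and telescope:

$$F(U)=\sum_\mu F_\mu U_\mu,\qquad F_\mu=\int_0^1F'(U_{<\mu}+\vartheta U_\mu)\,d\vartheta .$$

Here $F'$ is the real differential. By Bernstein's inequality and the chain rule, $|\nabla^jF_\mu|\lesssim\mu^j$ for $j\le M$. Hence

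$$|F_\mu U_\mu|\lesssim|U_\mu|,\qquad|\Delta^{M/2}(F_\mu U_\mu)|\lesssim\mu^M\mathcal A|U_\mu| .$$

The operator $1-P_{\le\lambda/16}$ is an average of translations. It is also $\lambda^{-M}\Delta^{M/2}$ composed with such an average. Using the first fact for $\mu\ge\lambda$ and the second for $\mu<\lambda$ gives the pointwise bound when $\lambda\ge16$. For $\lambda\le8$ that bound is immediate.

The $L^4$ bound follows, since $\|U_\mu\|_4\lesssim\epsilon\mu^{\kappa-s}\le\epsilon\mu^{-1-\kappa}$ and $M>1+\kappa$. ∎

**Lemma 5.** *Let $w',w''$ be waves in blocks $Q',Q''$, and let $Q$ be any block. Let $\lambda_1\le\lambda_2\le\lambda_3$ be the frequencies of these three blocks in increasing order. Then*

$$\|\tilde P_Q(a\,w'w'')\|_{Y_Q}\lesssim\epsilon\,\frac{\lambda_1^{2\kappa}}{\lambda_3}\Big(\frac{\lambda_2}{\lambda_3}\Big)^{1/2}[w'][w''].$$

*Proof.* Normalize $[w']=[w'']=1$, and let $\|\phi\|_{S_Q}\le1$. Relabel $\phi,w',w''$ as $\phi_1,\phi_2,\phi_3$, so that $\phi_i$ corresponds to the block $Q_i$ of frequency $\lambda_i$. Then $\|\phi_i\|_{S_{Q_i}}\lesssim1$. Any two of these functions include a wave, so (10) applies to every transversal pair.

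Call the triple *separated* if

$$|\pm\zeta_1\pm\zeta_2\pm\zeta_3|\ge\lambda_3/4$$

for all signs and all $\zeta_i\in B(\xi_{Q_i},3\delta\lambda_i)$. If the triple is separated, or if $\lambda_3\le8$, then

$$\tilde P_Q(a\,w'w'')=\tilde P_Q(a^{\lambda_3}w'w'').$$

In Cases 1 and 3 below we make this replacement first. In every case we then discard $\tilde P_Q$, multiply by $\phi$, and use Hölder's inequality.

*Case 1: $\lambda_3\ge32\lambda_2$.* The triple is separated, since $\frac12-\frac18-9\delta>\frac14$. Also $Q_1$ and $Q_3$ are transversal. The bound is

$$\|\phi_1\phi_3\|_2\,\|a^{\lambda_3}\|_4\,\|\phi_2\|_4\lesssim\lambda_1^{2\kappa}\lambda_3^{-1/2}\cdot\epsilon\lambda_3^{-1-\kappa}\cdot\lambda_2^\kappa\le\epsilon\lambda_1^{2\kappa}\lambda_3^{-3/2}.$$

*Case 2: $\lambda_3\le16\lambda_2$, and $Q_3$ is transversal to $Q_i$ for some $i\in\{1,2\}$.* Take $i=1$ if possible; if it is not possible, all three frequencies are comparable. Let $j$ be the remaining index. Either way, $\lambda_i\approx\lambda_1$ and $\lambda_j\approx\lambda_3$. By (15), the bound is

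$$\|\phi_i\phi_3\|_2\,\|a\phi_j\|_2\lesssim\epsilon\lambda_1^{2\kappa}\lambda_3^{-1}.$$

*Case 3: $Q_3$ is transversal to neither $Q_1$ nor $Q_2$.* All three frequencies are comparable, and $|\xi_{Q_i}-\xi_{Q_3}|\le\lambda_3/50$. A signed sum of three copies of $\xi_{Q_3}$ has length at least $|\xi_{Q_3}|$. So for $\lambda_3\ge16$ the triple is separated, since $\frac12-\frac1{25}-9\delta>\frac14$. The bound is

$$\|a^{\lambda_3}\|_4\prod_{i=1}^3\|\phi_i\|_4\lesssim\epsilon\lambda_3^{2\kappa-1}.\qquad∎$$

**Lemma 6.** *Let $v\in C([0,T];H^{s+1})\cap C^1([0,T];H^{-1})$ solve $(L_{g(u)}+i\eta\Lambda)v=f$. For a block $Q$ of frequency $\lambda$, give $v_Q$ the metric $G_\lambda$. Then*

$$[v_Q]\lesssim\|v_Q(0)\|+\|P_Qf\|_{Y_Q}+\sup\|\tilde P_Q(a\,Du\,Dv)\|_{Y_Q},$$

*where the supremum is over the schematic products with $a=F(u)$.*

*Proof.* We first check the hypothesis of Proposition 3. The function $(L_{G_\lambda}-L_0)v_Q=\partial_j(h_\lambda^{jk}\partial_kv_Q)$ is $\lambda^2$ times an average of the products $\tau_yh(u)\,\tau_zv_Q$. Since $|h(u)|\lesssim|u|^2$, (15) and (11) give

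$$\|\phi\,\tau_yh(u)\,\tau_zv_Q\|_1\lesssim\|\phi\,\tau_yu\|_2\,\|\tau_yu\,\tau_zv_Q\|_2\lesssim\epsilon^2\lambda^{-1}\|\phi\|_{S_Q}[v_Q].$$

Thus $\|(L_{G_\lambda}-L_0)v_Q\|_{Y_Q}\lesssim\lambda[v_Q]$.

Next, $v_Q$ satisfies

$$(L_{G_\lambda}+i\eta\Lambda)v_Q=P_Qf+\partial_j\tilde P_QW^j,\qquad W^j=h_\lambda^{jk}\partial_kv_Q-P_Q\big(h^{jk}(u)\partial_kv\big).$$

Here we used $W^j=\tilde P_QW^j$, which holds by Fourier support. Let $p_1$ and $p_2$ be the kernels of $P_{\le\delta\lambda/2}$ and $P_Q$. Since $\int p_1=1$,

$$W^j(x)=\iint p_1(y)p_2(z)\big[h^{jk}(u(x-y))-h^{jk}(u(x-z))\big]\partial_kv(x-z)\,dy\,dz .$$

Write the difference in brackets as the integral of $\nabla(h(u))$ along a segment. This gradient is a sum of terms $a\,Du$, and

$$\iint|p_1(y)p_2(z)|\,|y-z|\,dy\,dz\lesssim\lambda^{-1}.$$

So $\lambda W^j$ is an average of products $a\,Du\,Dv$. The derivative in $\partial_j\tilde P_Q$ costs a factor $\lambda$. Proposition 3 now gives the result. ∎

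## 6. A priori estimates

Put $\theta(x)=\min(x,x^{M-1})$ for $x>0$.

**Proposition 7.** *Assume (14) with $\epsilon$ sufficiently small.*

*(i) For every dyadic $\nu\ge1$,*

$$d_\nu\lesssim\sum_\lambda\theta(\lambda/\nu)\,\|P_\lambda u_0\|.\tag{17}$$

*(ii) Let $v$ be as in Lemma 6, with $f$ a finite sum of terms*

$$a\,DU\,Dv,\qquad\nabla(a\,DU\,v),\qquad c\,DU\,DU\,v,\tag{18}$$

*where $\|c\|_\infty\lesssim1$. Then $\|v\|_{L^\infty L^2}\lesssim\|v(0)\|$.*

*Proof.* (i) Take $U=u$. By Lemma 6, it suffices to estimate the terms $\tilde P_Q(a\,Du_\alpha\,Du_\mu)$ with $\alpha\le\mu$. Let $\lambda=\lambda_Q$.

If $\mu\ge\lambda/16$, Lemma 5 bounds the $Y_Q$ norm by a constant times

$$\epsilon\,\alpha^{2\kappa}\mu^{-1}\cdot\alpha d_\alpha\cdot\mu d_\mu\le\epsilon^2\alpha^{-\gamma}d_\mu .$$

This is summable in $\alpha$.

The remaining terms occur only for $\lambda\ge32$. They add up to $\tilde P_Q(a\,Du_<\,Du_<)$, where $u_<=P_{\le\lambda/32}u$ is an average of translates of $u$. As in Case 1 of Lemma 5, we may replace $a$ by $a^\lambda$. For $\|\phi\|_{S_Q}\le1$, the bounds (15), (16) and (11) give

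$$\|\phi\,Du_<\|_2\,\|a^\lambda Du_<\|_2\lesssim\epsilon^2\sum_\mu\min(1,\mu/\lambda)^Md_\mu .$$

Altogether,

$$d_\lambda\lesssim\sum_{\lambda_Q=\lambda}\|P_Qu_0\|+\epsilon^2\sum_\mu\min(1,\mu/\lambda)^Md_\mu .$$

The first sum is at most a constant times $\sum_{\mu\approx\lambda}\|P_\mu u_0\|$. Multiply by $\theta(\lambda/\nu)$ and sum in $\lambda$. The left side is finite, by (14) and $s>1$. Since $\theta(xy)\le\max(y,y^{M-1})\,\theta(x)$,

$$\sum_\lambda\theta(\lambda/\nu)\min(1,\mu/\lambda)^M\lesssim\theta(\mu/\nu).$$

So the term with $\epsilon^2$ can be absorbed into the left side, and (17) follows.

(ii) Put $e_\lambda=\sum_{\lambda_Q=\lambda}[v_Q]$. The regularity of $v$ and Bernstein's inequality show that $(e_\lambda)\in\ell^2$.

Consider the first two terms in (18), with $DU$ at frequency $\alpha$, $v$ at frequency $\mu$, and output in a block of frequency $\lambda$. Let $q=\min(\lambda/\mu,\mu/\lambda)$. In the notation of Lemma 5,

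$$\lambda_1\le\alpha,\qquad\lambda+\mu\le2\lambda_3,\qquad\lambda_2/\lambda_3\le\min(1,\alpha q).$$

The $Y_Q$ norm is therefore at most a constant times

$$\epsilon^2\alpha^{1-s}(\lambda+\mu)\,\frac{\alpha^{2\kappa}}{\lambda_3}\,(\alpha q)^{\gamma/2}e_\mu\lesssim\epsilon^2\alpha^{-\gamma/2}q^{\gamma/2}e_\mu .$$

For the third term in (18), we use (15) twice. If $\|\phi\|_{S_Q}\le1$, then

$$\|DU\,\phi\|_2\,\|DU\,v_\mu\|_2\lesssim\epsilon^2(\lambda\mu)^{-\gamma}e_\mu\le\epsilon^2q^{\gamma/2}e_\mu .$$

Lemma 6 now gives

$$e_\lambda\lesssim\sum_{\lambda_Q=\lambda}\|v_Q(0)\|+\epsilon^2\sum_\mu\min(\lambda/\mu,\mu/\lambda)^{\gamma/2}e_\mu .$$

Take $\ell^2$ norms and absorb the last term. This yields $\|v\|_{L^\infty L^2}\lesssim\|e\|_{\ell^2}\lesssim\|v(0)\|$. ∎

For $1<\sigma<M-1$, the sequence $x^{-\sigma}\theta(x)$, $x\in2^{\mathbb Z}$, is summable. So (17) bounds the sequence $(\nu^\sigma d_\nu)$ by the convolution of $(\lambda^\sigma\|P_\lambda u_0\|)$ with a fixed $\ell^1$ sequence. Consequently

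$$\sum_\nu\nu^{2\sigma}d_\nu^2\lesssim\|u_0\|_{H^\sigma}^2,\tag{19}$$

and the tails of this sum tend to zero uniformly in $T$, and uniformly for $u_0$ in a compact subset of $H^\sigma$. This range of $\sigma$ includes $[s,\sigma_*+2]$.

## 7. Proof of the theorem

Reversing time replaces $(g,N)$ by $(-g,-N)$ and preserves the hypotheses. So it suffices to consider $t\ge0$.

**Step 1: removing the bootstrap assumption.** Let $u$ be a regular solution of (13) on $[0,T_0]$. For $T\le T_0$, let $Z(T)=\sup_\lambda\lambda^sd_\lambda$, computed on $[0,T]$. Each $d_\lambda$ is continuous and nondecreasing in $T$.

If $\eta=0$, regularity and the equation give

$$\|u_Q\|_{L^\infty L^2}=o(\lambda^{-s-1}),\qquad\|L_{G_\lambda}u_Q\|_{L^\infty L^2}=O(\lambda^{-s+1}),\qquad\lambda=\lambda_Q\to\infty .$$

If $\eta>0$, the same holds with exponents $-s-2$ and $-s+2$. In both cases Bernstein's inequality gives $\lambda^{-\kappa}\|u_Q\|_4\lesssim(T_0\lambda)^{1/4}\|u_Q\|_{L^\infty L^2}$. Hence $\lambda^sd_\lambda\to0$ uniformly for $T\le T_0$, and $Z$ is continuous.

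For some constant $C_1$ we have $Z(0)\le C_1\|u_0\|_{H^s}$ and, by (19),

$$Z(T)\le\epsilon\quad\Longrightarrow\quad Z(T)\le C_1\|u_0\|_{H^s}.$$

Take $\epsilon_0=\epsilon/(2C_1)$. By continuity, (14), (17) and (19) hold for every regular solution with data in $\mathcal B$.

**Step 2: regular solutions.** Let $u_0\in\mathcal B\cap H^\infty$ and $0<\eta\le1$. The map

$$u\mapsto N(u,\nabla u)-\partial_j(h^{jk}(u)\partial_ku)$$

is Lipschitz from bounded subsets of $H^{s+2}$ to $H^s$. The semigroup $e^{t(i\Delta_0-\eta\Lambda)}$ maps $H^s$ to $H^{s+2}$ with norm $O((\eta t)^{-1/2})$. The contraction principle therefore gives a regular solution $u^\eta$ of (13), which continues as long as its $H^{s+2}$ norm stays bounded.

By (19), $u^\eta$ is global and is bounded in $L^\infty H^{s+2}$, uniformly in $\eta$. Then $\partial_tu^\eta$ is bounded in $L^\infty H^{s-2}$. By the Rellich and Arzelà–Ascoli theorems, a subsequence with $\eta\to0$ converges in $H^{s+1}_{\rm loc}$, locally uniformly in time. The limit $u$ solves (Q), and $u\in L^\infty H^{s+2}$, $u_t\in L^\infty H^{s-2}$. By interpolation, $u\in C([0,\infty);H^{s+1})$, so $u$ is regular.

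Now let $u,u'$ be regular solutions of (Q) with data in $\mathcal B$. Their difference $v=u-u'$ satisfies

$$L_{g(u)}v=N(u,\nabla u)-N(u',\nabla u')-\partial_j\big((h^{jk}(u)-h^{jk}(u'))\partial_ku'\big).$$

Take $U=(u,u')$. Then $h(u)-h(u')$ is a sum of terms $a\,v$. Since $N$ is a sum of terms $F(u)\,Du\,Du$, the right side has the form (18). Proposition 7(ii) gives

$$\|u-u'\|_{L^\infty L^2}\lesssim\|u_0-u_0'\|.\tag{20}$$

In particular, regular solutions are unique.

**Step 3: rough solutions.** Let $u_0^{(j)}\in\mathcal B\cap H^\infty$ converge in $H^s$ to $u_0\in\mathcal B$. By (20), the solutions $u^{(j)}$ form a Cauchy sequence in $C_b([0,\infty);L^2)$. By the remark after (19), their high-frequency tails are uniformly small in $L^\infty H^s$. So they converge in $C_b([0,\infty);H^s)$.

By (20), the limit $u$ does not depend on the approximating sequence. It solves (Q) in the sense of distributions, because $u^{(j)}\to u$ uniformly and $\nabla u^{(j)}\to\nabla u$ in $L^\infty L^2$.

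The bound (20) passes to the limit. So does (17), with $\|P_\nu u\|_{L^\infty L^2}$ in place of $d_\nu$. This gives (a), including continuity in time with values in $H^\sigma$. The argument of the first paragraph now applies to any convergent sequence in $\mathcal B$, which gives (b). Together with Step 2, this also proves (c).

**Step 4: scattering.** For regular solutions, (14) gives

$$\|Du\|_4\lesssim\sum_\lambda\lambda^{1+\kappa}d_\lambda\lesssim\epsilon,$$

uniformly in $T$. By Fatou's lemma, $u$ and $\nabla u$ lie in $L^4([0,\infty)\times\mathbb R^n)$ for all data in $\mathcal B$. Hence $N(u,\nabla u)$ and $h(u)\nabla u$ lie in $L^{4/3}([0,\infty)\times\mathbb R^n)$, and so does $L_0u_\lambda$ for each $\lambda$.

Lemma 2 with $f=0$ shows that $\|e^{it\Delta_0}\phi\|_4\lesssim_\lambda\|\phi\|$ when $\hat\phi$ is supported in $B(0,3\lambda)$. By Duhamel's formula and duality,

$$\|e^{-it_2\Delta_0}u_\lambda(t_2)-e^{-it_1\Delta_0}u_\lambda(t_1)\|\lesssim_\lambda\|L_0u_\lambda\|_{L^{4/3}([t_1,t_2]\times\mathbb R^n)}.$$

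The right side tends to zero as $t_1,t_2\to\infty$. The high-frequency tails of $u$ are small in $H^s$ uniformly in time, so $e^{-it\Delta_0}u(t)$ converges in $H^s$. Finally,

$$\|u_+-u_+'\|_{H^s}\le\|u-u'\|_{L^\infty H^s},$$

so (b) gives the continuity in (d). This completes the proof for (Q).

**Step 5: the equation (DQ).** Keep $s>\frac{n+1}2$, and take data small in $H^{s+1}$. Add $i\eta\Lambda u$ to the left side of (DQ), and put

$$\mathbf u=(\mathbf u^0,\mathbf u^1,\dots,\mathbf u^n)=(u,\partial_1u,\dots,\partial_nu).$$

Differentiating the equation gives, for $1\le l\le n$,

$$(L_{g(\mathbf u)}+i\eta\Lambda)\mathbf u^0=N(\mathbf u)+\partial_j[g^{jk}(\mathbf u)]\,\partial_k\mathbf u^0,$$

$$(L_{g(\mathbf u)}+i\eta\Lambda)\mathbf u^l=\partial_l[N(\mathbf u)]-\partial_l[g^{jk}(\mathbf u)]\,\partial_j\mathbf u^k+\partial_j[g^{jk}(\mathbf u)]\,\partial_k\mathbf u^l .$$

The right sides are cubic and at most quadratic in $\nabla\mathbf u$. So this is a system of the form (13).

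For $\eta>0$, solve the viscous version of (DQ) in $H^{s+3}$ by the contraction of Step 2. Then $\mathbf u$ is a regular solution of the system, and Steps 1–4 apply to it. The linear relations $\mathbf u^l=\partial_l\mathbf u^0$ survive all the limits. Since $\|\mathbf u\|_{H^\sigma}\approx\|u\|_{H^{\sigma+1}}$, we obtain the theorem for (DQ), with the Lipschitz bound of (b) in $H^1$.

To obtain that bound in $L^2$, let $v=u-u'$ be the difference of two regular solutions of (DQ). Then

$$L_{g(\mathbf u)}v=\partial_j[g^{jk}(\mathbf u)]\,\partial_kv+N(\mathbf u)-N(\mathbf u')-\big(g^{jk}(\mathbf u)-g^{jk}(\mathbf u')\big)\partial_j\partial_ku' .$$

The components of $\mathbf u-\mathbf u'$ have the form $Dv$. So, with $U=(\mathbf u,\mathbf u')$, the right side is a sum of terms $a\,DU\,Dv$. Proposition 7(ii) gives (20), which passes to rough solutions as before. ∎

## References

[IPT] M. Ifrim, B. Pineau, D. Tataru, *Global solutions for cubic quasilinear ultrahyperbolic Schrödinger flows*, arXiv:2504.06230.

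[IPT2] M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.

[IT] M. Ifrim, D. Tataru, *Global solutions for cubic quasilinear Schrödinger flows in two and higher dimensions*, arXiv:2404.09970.

[KPRV] C. Kenig, G. Ponce, C. Rolvung, L. Vega, *The general quasilinear ultrahyperbolic Schrödinger equation*, Adv. Math. 206 (2006), 402–433.

[KPV] C. Kenig, G. Ponce, L. Vega, *The Cauchy problem for quasi-linear Schrödinger equations*, Invent. Math. 158 (2004), 343–388.

[M] Y. Meyer, *Remarques sur un théorème de J.-M. Bony*, Rend. Circ. Mat. Palermo (2), suppl. 1 (1981), 1–20.

[MMT] J. Marzuola, J. Metcalfe, D. Tataru, *Quasilinear Schrödinger equations II: Small data and cubic nonlinearities*, Kyoto J. Math. 54 (2014), 529–546.

[PT] B. Pineau, M. Taylor, *Low regularity solutions for the general quasilinear ultrahyperbolic Schrödinger equation*, arXiv:2310.19221.

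[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009), 261–290.

[S] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton University Press, 1970.

[SZ] J. Shao, Y. Zhou, *Local well-posedness for the quasilinear Schrödinger equations via the generalized energy method*, arXiv:2311.02556.

[T] T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001), 443–544.

[TVV] T. Tao, A. Vargas, L. Vega, *A bilinear approach to the restriction and Kakeya conjectures*, J. Amer. Math. Soc. 11 (1998), 967–1000.

[TZ] L. Tu, Y. Zhou, *Physical space proof of bilinear estimates and applications to nonlinear dispersive equations*, arXiv:2410.13656.
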